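\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,tabularx,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\II}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\oV}{\overline V}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
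\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}

\title[The nilpotency class of $\omega$-categorical groups]{Model-theoretic bounds on the nilpotency class of $\omega$-categorical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $\omega$-categorical group whose theory is NSOP$_1$, or equivalently NSOP$_3$, has a subgroup of finite index which is nilpotent of class at most $2$. The same holds for Lie rings and associative rings. Thus SOP$_3$, which d'Elb\'ee, M\"uller, Ramsey and Siniora found in the generic nilpotent groups of class at least $3$, occurs in every $\omega$-categorical group that is not virtually of class at most $2$. The proof combines a vanishing theorem for bilinear maps with a chain condition for NSOP$_3$ theories. It also shows that $\omega$-categorical stable groups are abelian-by-finite.
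\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the first theorems on stable groups, due to Felgner \cite{Fel} and to Baur, Cherlin and Macintyre \cite{BCM}, says that an $\omega$-categorical stable group is nilpotent-by-finite. Macpherson \cite{Mac} later obtained the same conclusion for all $\omega$-categorical groups without the strict order property. Neither argument bounds the nilpotency class, and bounds have required a rank. An $\omega$-categorical group is abelian-by-finite if it is $\omega$-stable \cite{BCM}. It is finite-by-abelian-by-finite if it is supersimple, by Evans and Wagner \cite{EW}, of finite burden, by Dobrowolski and Wagner \cite{DW}, or finite-dimensional, by Invitti \cite{Inv}. The conjecture that stability is enough for the first of these results goes back to \cite{BCM}.

Beyond simple theories, the main examples are the generic groups $\mathbf G_{c,p}$ of class $c$ and prime exponent $p>c$. Baudisch \cite{Bau} showed that $\mathbf G_{2,p}$ has TP$_2$. D'Elb\'ee, M\"uller, Ramsey and Siniora \cite{DMRS} proved that $\mathbf G_{2,p}$ is NSOP$_1$, whereas $\mathbf G_{c,p}$ has SOP$_3$ and is NSOP$_4$ for every $c\geq 3$. Their witness to SOP$_3$ is a particular Lie algebra, which is available because a Fra\"iss\'e limit is universal. One may ask whether the change between classes $2$ and $3$ is caused by this universality, so that a more restrictive amalgamation class could avoid it. We show that no $\omega$-categorical construction avoids it.

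\begin{theorem*}
Let $G$ be a group interpretable in an $\omega$-categorical NSOP$_3$ theory. Then $G$ has a definable subgroup of finite index which is nilpotent of class at most $2$.
\end{theorem*}

By theorems of Mutchnik \cite{Mut1} and Chernikov \cite{Che}, NSOP$_3$ and NSOP$_1$ are equivalent. Our proof uses that equivalence only to pass to NSOP$_1$. It applies equally to Lie rings and associative rings, and it gives stronger conclusions in simple and stable theories, among them the conjecture just mentioned. Together with \cite{Mac} and \cite{DMRS}, this yields the following picture of $\omega$-categorical groups up to finite index. The last row shows that the bounds in the last three columns are optimal.

\begin{center}\small
\begin{tabularx}{\textwidth}{|X|X|X|X|}
\hline
Stable & Simple & NSOP$_1$ $=$ NSOP$_3$ & NSOP$_4$\\ \hline
Abelian & Finite-by-abelian & Class at most $2$ & Nilpotent, of any class\\ \hline
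Vector spaces & Extra-special groups & $\mathbf G_{2,p}$ & $\mathbf G_{c,p}$\\ \hline
\end{tabularx}
\end{center}

The idea is to find, in any group of essential class at least $3$, infinitely many triples of elements which commute with one another while each has a nontrivial triple commutator. Sums of these elements then realize a configuration like the one in \cite{DMRS}. The first difficulty is to produce any commuting elements at all. In Section \ref{sec:vanishing} we show that every bilinear map on infinite spaces in an $\omega$-categorical structure vanishes on a product of infinite subspaces. This requires no tameness assumption.

The second difficulty is to make elements commute without making their triple commutators trivial. In a simple theory one would use generic types and stabilizers, but these do not carry over in any direct way to NSOP$_1$ theories; see \cite{Bos}. In Section \ref{sec:limits} we prove a chain condition which replaces them: in an NSOP$_3$ theory, every indiscernible sequence of subspaces has a well-defined limit. We also find sequences whose limit is definable over $\acl(\emptyset)$. This lets us do without the existence axiom for forking, which can fail in NSOP$_1$ theories \cite{Mut2}. In Section \ref{sec:class} we combine these results with Kim's lemma to prove the Main Theorem.

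\section{Preliminaries}

Throughout, $T$ is a complete $\omega$-categorical theory and $\M$ is a monster model of $T^{\mathrm{eq}}$. So ``definable'' means interpretable with parameters, and $\acl$ and $\dcl$ include imaginaries. The letter $C$ denotes a finite tuple of parameters. A \emph{conjugate} is an image under $\Aut(\M)$. A \emph{space} is a definable vector space over a prime field $\F_p$. We write bilinear maps as products. Then $AB$ is the group generated by the products $ab$ with $a\in A$ and $b\in B$, and $\Ann(a)$ is the kernel of multiplication by $a$.

\subsection{Countable categoricity}

We use the following consequences of the Ryll-Nardzewski theorem freely.

\begin{fact}\label{RN}
Let $X$ be a sort.
\begin{enumerate}
\item Every $\Aut(\M/C)$-invariant subset of $X$ is $C$-definable. In particular, $T$ eliminates $\exists^\infty$, and a definable subset of a definable group generates a definable subgroup in boundedly many steps.
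\item The number of $C$-definable subsets of $X$ and the cardinality of $X\cap\acl(C)$ are finite, and bounded in terms of $X$ and the sorts of the entries of $C$.
\item $X$ has finitely many $\acl(\emptyset)$-definable subsets.
\end{enumerate}
\end{fact}

By (3), an $\acl(\emptyset)$-definable group $G$ has a least $\acl(\emptyset)$-definable subgroup $G^0$ of finite index. We call $G$ \emph{connected} if $G=G^0$. We call it \emph{minimal} if it is infinite and its proper $\acl(\emptyset)$-definable subgroups are finite.

\begin{lemma}\label{pairing}
Let $X$ be an infinite subset of a sort and let $n<\omega$. For every $C$, there is a tuple in $X^{n+1}$ which is not algebraic over $Cy$ for any $y\in X^n$.
\end{lemma}

\begin{proof}
Otherwise, by induction, every finite subset of $X$ lies in $\acl(Cy)$ for some $y\in X^n$. This contradicts Fact \ref{RN}(2).
\end{proof}

\subsection{Dividing lines}

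Simple theories are NSOP$_1$, NSOP$_1$ implies NSOP$_3$ \cite{DS}, and NSOP$_3$ excludes the strict order property. Conversely, NSOP$_3$ implies NSOP$_1$ \cite{Che,Mut1}. These properties enter through three facts.

\begin{fact}[\cite{SU}; see {\cite[Lemma 2.3]{Che}}]\label{SOP3}
Let $\varphi(x;y)$ and $\psi(x;y)$ be formulas. Suppose that for every $n$ there are $c_1,\dots,c_n$ such that
\begin{itemize}
\item $\{\varphi(x;c_i):i\leq k\}\cup\{\psi(x;c_i):i>k\}$ is consistent for each $k$, and
\item $\{\psi(x;c_i),\varphi(x;c_j)\}$ is inconsistent whenever $i<j$.
\end{itemize}
Then $T$ has SOP$_3$.
\end{fact}

\begin{fact}[Kim's lemma {\cite[Theorem 3.16]{KR}}]\label{Kim}
Suppose $T$ is NSOP$_1$, $N$ is a model, and $q,q'$ are global $N$-invariant types with the same restriction to $N$. If the instances of a formula over $N$ along a Morley sequence in $q$ over $N$ are consistent, then so are its instances along a Morley sequence in $q'$ over $N$.
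\end{fact}

\begin{fact}[\cite{Mac}]\label{Macpherson}
An $\omega$-categorical group without the strict order property is nilpotent-by-finite.
\end{fact}

\subsection{Ordered vector spaces}

Order $\F_p$ with $0$ least. A \emph{natural order} on a finite $\F_p$-vector space is the order obtained from an ordered basis by comparing two vectors at the largest basis vector where they differ. The naturally ordered finite vector spaces form a Fra\"iss\'e class, whose limit we denote by $\E$. This class has the Ramsey property, by the Graham--Leeb--Rothschild theorem \cite{GLR}; see \cite[Section 6]{KPT}. Compactness gives the following.

\begin{fact}\label{GLR}
Every infinite $C$-definable space contains a linear copy of $\E$ in which all order-preserving linear isomorphisms between finite subspaces are elementary over $C$.
\end{fact}

\section{Vanishing of bilinear maps}\label{sec:vanishing}

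\subsection{Stages of the proof}

This section uses only $\omega$-categoricity. Its goal is the following theorem.

\begin{theorem}\label{vanishing}
Let $U\times V\to W$ be a definable bilinear map of spaces, with $U$ and $V$ infinite. Then there are infinite subspaces $A\leq U$ and $B\leq V$, not necessarily definable, with $AB=0$.
\end{theorem}

Call the pair $(U,V)$ \emph{regular} if $U$ and $V$ are infinite and every nonzero element of either has finite annihilator in the other. Regularity passes to infinite definable subspaces.

A counterexample to the theorem yields a regular pair. Indeed, by compactness, $\min(\dim A,\dim B)$ is then bounded over all $A,B$ with $AB=0$. So there is a maximal finite subspace $A\leq U$ whose annihilator $V'$ is infinite. Likewise there is a maximal finite subspace $B\leq V'$ whose annihilator $U'$ in $U/A$ is infinite. The pair $(U',V'/B)$ is regular.

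We therefore fix a regular pair $(U,V)$, name its parameters, put $W=UV$, and work towards a contradiction. All statements below have a symmetric version with $U$ and $V$ exchanged. After defining a real-valued size for definable sets, we proceed in three stages.

\begin{itemize}
\item[(I)] We reduce to the case where both $U$ and $V$ have positive size.
\item[(II)] We find $\ell$ independent subspaces of $V$, each defined using $O(\log^2\ell)$ elements of a prescribed infinite subspace of $U$.
\item[(III)] We deduce that a small subspace of $U$ supplies the parameters for a much smaller subspace of $V$, and that sets of all intermediate sizes exist.
\end{itemize}

Iterating (III) gives long tuples of very small size. In Subsection \ref{conclusion} we encode each of them in four elements, contradicting Fact \ref{RN}(2).

\subsection{The size of a definable set}

\begin{definition}
For definable sets $Y$ and $Z$, write $Y\preceq Z$ if there is $C$ such that every $y\in Y$ lies in $\acl(Cz)$ for some $z\in Z$. The \emph{size} of $Y$ is
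\[\mu(Y)=\inf\{m/n: Y^n\preceq W^m\}.\]
We write $\mu(y/C)$ for the size of the set of realizations of $\tp(y/C)$.
\end{definition}

The relation $\preceq$ is transitive and compatible with products. Hence $\mu$ is monotone for $\preceq$, and $\mu(Y\times Z)\leq\mu(Y)+\mu(Z)$ and $\mu(Y^n)=n\mu(Y)$. If $Y^n\preceq W^m$ and $Z^n\preceq W^m$, then $(Y\cup Z)^{nk}\preceq W^{m(k+1)}$ for all $k$. So $\mu(Y\cup Z)=\max(\mu(Y),\mu(Z))$. In particular, $\mu(Y)=\max_{y\in Y}\mu(y/C)$ when $Y$ is $C$-definable.

By Lemma \ref{pairing}, $\mu(W)=1$. By regularity, $\mu(U),\mu(V)\leq1$. By Fact \ref{RN}(1), $W\preceq(U\times V)^k$ for some $k$, so $\mu(U)$ and $\mu(V)$ are not both zero.

The next lemma is our coding device. It adapts an argument familiar from sum-product estimates \cite{BKT}.

\begin{lemma}\label{hash}
Let $Y\subseteq U$ be definable and let $Z$ be a definable set of tuples $(w_1,w_2,v_1,v_2,x)$ with $w_i\in W$ and $v_i\in V$. Suppose $Y\not\preceq Z^2$, as is the case when $\mu(Y)>2\mu(Z)$. Then for some $a\in Y$ the map
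\[(w_1,w_2,v_1,v_2,x)\mapsto(w_1+av_1,\ w_2+av_2,\ x)\]
is injective on $Z$.
\end{lemma}

\begin{proof}
If two distinct points of $Z$ have the same image, then $a(v_i-v_i')=w_i'-w_i$ for some $i$ with $v_i\neq v_i'$. By regularity, $a$ is algebraic over these two points.
\end{proof}

Applying the lemma to one coordinate at a time gives:

\begin{corollary}\label{embed}
If $Z\subseteq U^r\times V^s$ is definable, $U\not\preceq Z^2$ and $V\not\preceq Z^2$, then some map $(\bar u,\bar v)\mapsto\sum u_ib_i+\sum a_jv_j$ is injective on $Z$. If $r=0$, it suffices that $U\not\preceq Z^2$.
\end{corollary}

As in the quasi-endomorphism arguments of \cite{BCM,EW}, it is convenient to ignore finite spaces. Fix $C$. For a finite subspace $A\leq U$, let $\CC_A$ be the abelian category of $CA$-definable spaces and $CA$-definable linear maps, modulo the Serre subcategory of finite spaces. Its subobjects are the $CA$-definable subspaces up to commensurability. So every object has finitely many subobjects, the Hom-sets are finite, and $\End(S)$ is a finite field when $S$ is simple. For $A\leq B$, the natural functor $\CC_A\to\CC_B$ is exact and faithful.

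Given a $C$-definable $V_0\leq V$, put $\oV=V/V_0$ and $W_A=W/AV_0$. Each $a\in A$ is a morphism $\oV\to W_A$. Thus a subspace $X\leq\Hom(S,\oV)$ gives a subspace $AX\leq\Hom(S,W_A)$. The following is a version of the shrunk subspace criterion for noncommutative rank \cite{FR}.

\begin{lemma}\label{shrunk}
Let $\lambda$ be a positive integer with $\mu(\oV)>1/\lambda$. For every finite $A\leq U$ there are a simple subobject $S$ of $\oV$ in $\CC_A$ and a nonzero $\End(S)$-subspace $X\leq\Hom(S,\oV)$ such that
\[\dim(AX/AX')\leq\lambda\dim(X/X')\quad\text{for all } X'\leq X.\]
\end{lemma}

\begin{proof}
For an $\F_p$-subspace $X$ of $\Hom(S,\oV)$, put $\delta(X)=\dim AX-\lambda\dim X$. Suppose $\delta(X)\geq1$ for all $S$ and all $X\neq0$. Choose an $r\times\lambda r$ matrix over $A$ uniformly at random, and view it as a morphism $\oV^{\lambda r}\to W_A^r$. If it is not a monomorphism, it kills a nonzero tuple in $\Hom(S,\oV)^{\lambda r}$ for some simple $S\leq\oV$. A tuple whose entries span $X$ is killed with probability $p^{-r\dim AX}$, and there are at most $p^{\lambda r\dim X}$ such tuples. There are finitely many pairs $(S,X)$, so for large $r$ some matrix is a monomorphism. Then $\oV^{\lambda r}\preceq W^r$, a contradiction.

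So for some $S$ there is $X\neq0$ with $\delta(X)\leq0$. As $\delta$ is submodular, there is a largest subspace of $\Hom(S,\oV)$ on which it attains its minimum. This subspace is nonzero and invariant under $\End(S)^\times$, and it satisfies the inequality.
\end{proof}

\subsection{Stage I -- Balancing the two sides}

\begin{proposition}\label{balance}
After replacing $U$ and $V$ by infinite definable subspaces, and $W$ by their product, both $\mu(U)$ and $\mu(V)$ are positive.
\end{proposition}

\begin{proof}
Suppose not. Then in every pair of infinite definable subspaces, exactly one member has size zero, computed relative to that pair. Write $\{U,V\}=\{G_0,G_1\}$, where $G_1$ has size zero. We construct $d_i\in G_i$ and infinite subspaces $G_{i+2}<G_i$, definable over $d_0,\dots,d_i$, such that $G_{i+1}$ has size zero for the pair $(G_i,G_{i+1})$.

Let $C=(d_0,\dots,d_{i-1})$. For $d\in G_i$, put $[d]=G_i\cap\acl(G_{i+1}Cd)$. This subspace is invariant over $Cd$, hence definable, and $[d]\preceq G_{i+1}^n$ for some $n$. Apply Lemma \ref{shrunk} with $\oV=G_i$ and a finite $A\leq G_{i+1}$. Nonzero elements of $A$ are monomorphisms, so $\dim A\leq\dim AX\leq\lambda\dim X$. An $\F_p$-basis of $X$ embeds $S$ in $G_i^{\dim X}$ so that each nontrivial linear combination of the coordinates has finite kernel on the image. A point of the image outside $\acl(CA)$ therefore has linearly independent coordinates, which are interalgebraic over $CA$. Thus $\dim[d]$ is unbounded. Since there are finitely many types over $C$, some $[d_i]$ is infinite. Put $G_{i+2}=[d_i]$.

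Since $G_{i+2}\preceq G_{i+1}^n$, the space $G_{i+2}$ has size zero for the pair $(G_i,G_{i+1})$, so it is a proper subspace of $G_i$. For the same reason it is the member of size zero in the pair $(G_{i+1},G_{i+2})$. This completes the construction.

Let $Z_i=(G_iG_{i+1})^2\times G_i^2$. Then $Z_{i+1}\preceq G_{i+1}^{n'}$ for some $n'$, so $G_i\not\preceq Z_{i+1}^2$. By Lemma \ref{hash}, some $a_i\in G_i$ gives an injection $h_i:Z_{i+1}\to(G_iG_{i+1})^2$. Fix $t$ and define $z_i\in Z_i$ by $z_t=0$ and $z_i=(h_i(z_{i+1}),d_i,a_i)$. Then $z_{i+1}$ is definable over $z_i,d_0,\dots,d_{i-1}$. Hence $d_0,\dots,d_{t-1}\in\dcl(z_0)$. So an arbitrarily long part of the chain $G_0>G_2>\cdots$ is definable over a single point of $Z_0$, contradicting Fact \ref{RN}(2).
\end{proof}

\subsection{Stage II -- Independent subspaces}

We need a small-field variant of an argument of Flanders \cite{Fla}.

\begin{lemma}\label{Flanders}
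Let $A$ be an additive group of linear maps $X\to Y$, each of rank at most $r$. Then some $X'\leq X$ of codimension at most $2r$ satisfies $\dim AX'\leq2r$.
\end{lemma}

\begin{proof}
We use induction on $r$, and may assume that some $a\in A$ has rank $r>0$. Suppose $b\in A$ induces a map $\ker a\to Y/aX$ of rank $r'$. In suitable bases, $a$ and $b$ have submatrices
$\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}b_{11}&b_{12}\\b_{21}&b_{22}\end{smallmatrix}\right)$
of size $r+r'$, with $b_{22}$ invertible. For $e=b_{11}-b_{12}b_{22}^{-1}b_{21}$ we get
\[2r\geq\rk b+\rk(a+b)\geq2r'+\rk e+\rk(1+e)\geq2r'+r.\]
So $r'\leq r/2$. Now apply the induction hypothesis to the induced maps $\ker a\to Y/aX$.
\end{proof}

Call subspaces $S_1,\dots,S_\ell$ \emph{independent} if the sum map on $\prod S_i$ has finite kernel.

\begin{proposition}\label{split}
Let $P\leq U$ and $V_0\leq V$ be $C$-definable, with $P$ infinite. Given integers $\lambda\geq1$ and $\ell\geq2$, put
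\[t=\lceil\log_2\ell\rceil,\quad m=3t,\quad m_0=\lceil(2\lambda+2)\log(\lambda\ell)\rceil,\quad n=m_0+m+6mt.\]
Assume that
\begin{enumerate}
\item[(a)] $\mu(\oV)>1/\lambda$;
\item[(b)] if $A\leq P$ and $\dim A\leq n$, then each nonzero $a\in A$ has finite kernel as a map $\oV\to W_A$.
\end{enumerate}
Then $\oV$ has $\ell$ independent infinite subspaces, each of which is definable over $C$ and some $n$ elements of $P$.
\end{proposition}

\begin{proof}
Suppose not. Then the socle of $\oV$ in $\CC_B$ has length less than $\ell$ whenever $B\leq P$ and $\dim B\leq n$. Embed $\E$ in $P$ as in Fact \ref{GLR}.

\emph{Step 1: relations.} Choose $A\leq\E$ of dimension $m_0+m$. Take $S$ and $X$ from Lemma \ref{shrunk}, and let $F=\End(S)$. Then $\dim_FX<\ell$ and $\dim_FAX<\lambda\ell$. Given $A_0\leq A$, let $r$ be the largest $F$-rank of a map $a:X\to AX/A_0X$ with $a\in A$. Lemmas \ref{Flanders} and \ref{shrunk} give $\dim_F(AX/A_0X)\leq2r+2\lambda r$. So adjoining a suitable element to $A_0$ multiplies this dimension by at most $1-1/(2\lambda+2)$. After $m_0$ steps it is zero. Hence there is $A'\leq A$ of codimension $m$ with
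\[A'X=AX.\]

\emph{Step 2: making $S$ uniform.} We claim that there are $A\leq A^+\leq\E$ with $\dim A^+\leq n-6m$ and a simple $S^+\leq S$ in $\CC_{A^+}$ such that
\begin{equation}
S^+\text{ has simple socle in }\CC_B\text{ whenever }A^+\leq B\leq\E\text{ and }\dim B/A^+\leq6m.\tag{$*$}
\end{equation}
Otherwise we can split $S$ into two independent simple subobjects using $6m$ new parameters, split each of these in the same way, and so on. After $t$ rounds we have $2^t\geq\ell$ independent subspaces, each defined over $C$ and $n$ elements of $P$. This is a contradiction.

Replace $S$ by $S^+$, $F$ by $\End(S^+)$, and $X$ by the $F$-span of its restriction to $S^+$. We still have $0<\dim_FX<\ell$ and $A'X=AX$.

Regard $X$ as an abstract finite $F$-vector space and let $\Omega=\Hom_{\F_p}(X,\oV)$. This is a power of $\oV$, on which each $\xi\in F$ acts $C$-definably by $(\xi z)(x)=z(x\xi)$. Evaluation identifies $S$ with an $F$-invariant subobject of $\Omega$. Let $a_1,\dots,a_m$ be a basis of $A$ over $A'$. Since $a_jX\subseteq A'X$, the following equations hold on $S$, with values in $W_A$:
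\begin{equation}
a_jz(x)=\sum_{x'\in X}b_{jxx'}\,z(x')\qquad(j\leq m,\ x\in X),\tag{$**$}
\end{equation}
for suitable $b_{jxx'}\in A'$.

\emph{Step 3: a cube of copies of $S$.} Choose $q_{j,k}\in\E$, for $j\leq m$ and $k\in\{-1,0,1,2\}$, so that these vectors in lexicographic order, followed by a basis of $A^+$, form an ordered basis inducing the order on their span. Choose linear forms $\chi_j$ on $A^+$ which vanish on $A'$ and satisfy $\chi_j(a_i)=\delta_{ij}$. For $\nu\in\{-1,0,1,2\}^m$, the map
\[g_\nu:A^+\to\E,\qquad a\mapsto a+\sum_j\chi_j(a)q_{j,\nu_j}\]
is order-preserving, hence elementary over $C$. It fixes $A'$ pointwise and sends $a_j$ to $a_j+q_{j,\nu_j}$. Let $S_\nu=g_\nu(S)\leq\Omega$. By homogeneity of $\E$, it satisfies $(*)$ with $g_\nu A^+$ in place of $A^+$.

Let $B$ be spanned by $A^+$ and all $q_{j,0}$ and $q_{j,1}$, and work in $\CC_B$. We claim that the $S_\nu$ with $\nu\in\{0,1\}^m$ are independent. Fix $j$. The sum of those with $\nu_j=k$ satisfies the $j$-th equations $(**)$ with $a_j+q_{j,k}$ in place of $a_j$. On the intersection of the two sums we thus have $(q_{j,0}-q_{j,1})z(x)=0$ in $W_B$ for all $x$. By (b), this intersection is zero, and the claim follows.

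\emph{Step 4: isomorphisms are $F$-linear.} For $\nu\in\{0,1\}^m$, let $T_\nu$ be the socle of $S_\nu$ in $\CC_B$. It is simple by $(*)$, and it is $F$-invariant. Suppose $T_\nu\cong T_{\nu'}$. The endomorphism rings of these objects are finite fields containing $F$. So every isomorphism between them is $\tau$-semilinear, for one and the same $\tau\in\Aut(F)$. We show that $\tau=1$.

Put $\nu''=2\nu'-\nu$. The pairs $(\nu,\nu')$, $(\nu',\nu'')$ and $(\nu,\nu'')$ have the same order type in each coordinate. So there are automorphisms $\sigma_1,\sigma_2$ of $\E$ carrying $(g_\nu,g_{\nu'})$ to $(g_{\nu'},g_{\nu''})$ and to $(g_\nu,g_{\nu''})$ respectively. They transport our isomorphism to $\tau$-semilinear isomorphisms between the corresponding socles in $\CC_{\sigma_1B}$ and $\CC_{\sigma_2B}$.

The space $B'=B+\sigma_1B+\sigma_2B$ has dimension at most $\dim A^++6m$. By $(*)$, each of $S_\nu$, $S_{\nu'}$ and $S_{\nu''}$ has simple socle in $\CC_{B'}$. Our three isomorphisms restrict to $\tau$-semilinear isomorphisms between these socles. Comparing the composite of the first two with the third gives $\tau^2=\tau$.

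\emph{Step 5: counting.} Each $T_\nu$ embeds in $\oV$, so the $T_\nu$ fall into fewer than $\ell$ isomorphism classes. Fix one of them, say $T'$, and let $F'=\End(T')$. By Steps 3 and 4, the members of its class give $F$-linear morphisms $T'\to\Omega$ which are linearly independent over $F'$. The $F$-linear morphisms $T'\to\Omega$ form the space $\Hom_F(X,\Hom(T',\oV))$, whose dimension over $F'$ is
\[\dim_FX\cdot\dim_{F'}\Hom(T',\oV)<\ell^2.\]
Therefore $2^m<\ell^3$, contrary to the choice of $m$.
\end{proof}

\subsection{Stage III -- From one scale to the next}

By Proposition \ref{balance}, we may now assume that $c=\min(\mu(U),\mu(V))>0$. Put $\kappa=4/c$. Below, ``small'' means small enough in terms of $c$ alone.

\begin{lemma}\label{fibre}
Let $x$ be a finite tuple from $U\cup V$ and let $y$ be any finite tuple. If $\mu(x/Cy)<c/4$, then $\mu(xy/C)\leq\mu(y/C)+\kappa\mu(x/Cy)$.
\end{lemma}

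\begin{proof}
Let $\eps=\mu(x/Cy)$ and let $J$ be a positive integer with $J\eps<c/2$. Take any $Jk$ realizations $(x_i,y_i)$ of $\tp(xy/C)$ and divide them into $k$ blocks of length $J$. For each block, form the product of the sets defined by $\tp(x_i/Cy_i)$. The union $Z$ of these $k$ products is definable over $C$ and the $y_i$, and $\mu(Z)\leq J\eps<c/2$. By Corollary \ref{embed}, $Z$ injects into $W$ by a map with $J|x|$ coefficients in $U\cup V$. So the $x_i$ are definable over $C$, the $y_i$, these coefficients, and $k$ elements of $W$. It follows that
\[Jk\,\mu(xy/C)\leq Jk\,\mu(y/C)+J|x|+k.\]
Letting $k\to\infty$ gives $\mu(xy/C)\leq\mu(y/C)+1/J$. Take $J=\lceil c/(4\eps)\rceil$, or let $J\to\infty$ if $\eps=0$.
\end{proof}

Write $n(\rho)=\lceil\log^3(1/\rho)\rceil$.

\begin{lemma}\label{small}
Let $\rho>0$ be small. Let $P\leq U$ and $V_0\leq V$ be $C$-definable, with $P$ infinite and $\mu(V_0)\leq\rho/n(\rho)$. Then there is $V_0\leq S\leq V$, definable over $C$ and $n(\rho)$ elements of $P$, such that $S/V_0$ is infinite and $\mu(S)\leq\rho$.
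\end{lemma}

\begin{proof}
Put $\lambda=\lceil2/c\rceil$ and $\ell=\lceil9/(c\rho)\rceil$. The number $n$ of Proposition \ref{split} is $O(\log^2(1/\rho))$, so it is at most $n(\rho)$. Lemma \ref{fibre} gives $\mu(V)\leq\mu(\oV)+\kappa\mu(V_0)$, so (a) holds. If (b) fails for some $a\in A$, take $S=\{v:av\in AV_0\}$. By regularity $S\preceq V_0^n$, and we are done.

Otherwise, let $S_1,\dots,S_\ell\leq V$ be the preimages of the subspaces given by the proposition. Each fibre of the sum map $\prod S_i\to V$ lies in finitely many cosets of $V_0^\ell$. Since $\ell\mu(V_0)<c/4$ for small $\rho$, Lemma \ref{fibre} gives $\mu(\prod S_i)\leq2$.

Suppose $\mu(S_i)>\rho$ for all $i$, and let $J=\lceil1/\rho\rceil$. Then $S_i^J\not\preceq W$, so $U\preceq S_i^{2J}$ by Corollary \ref{embed}. Hence $U^\ell\preceq(\prod S_i)^{2J}$, and $\ell c\leq4J\leq8/\rho$. This contradicts the choice of $\ell$.
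\end{proof}

\begin{lemma}\label{scales}
Let $\eps>0$ be small and let $L=\log(1/\eps)$. Suppose $U$ has an infinite $C$-definable subspace $P$ of size at most $\eps$. Then for every $\delta\in[\eps,\sqrt\eps\,]$ there is a $C$-definable $Y\subseteq V$ with $\delta<\mu(Y)\leq L^4\delta$.
\end{lemma}

\begin{proof}
Let $V_0=\{v\in V:\mu(v/C)\leq\delta\}$. If there is no such $Y$, then $V_0$ contains every $C$-definable subset of $V$ of size at most $L^4\delta$. In particular it contains $V_0+V_0$, so it is a subspace. Apply Lemma \ref{small} with $\rho=\lceil L^3\rceil\delta$, noting that $n(\rho)\leq\lceil L^3\rceil$. For $s\in S\setminus V_0$, Lemma \ref{fibre} gives
\[\mu(s/C)\leq n(\rho)\eps+\kappa\rho\leq L^4\delta.\]
So $s\in V_0$, a contradiction.
\end{proof}

\subsection{Conclusion}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Let $\eps_0$ be small and let $\eps_{i+1}=\eps_i^2$. Using Lemma \ref{small} with $V_0=0$, and its symmetric version, construct $C_0\subseteq C_1\subseteq\cdots$ and infinite $C_i$-definable subspaces $P_i\leq U$ and $Q_i\leq V$ of size at most $\eps_i$. Here $C_{i+1}=C_ie_i$, where $e_i$ consists of $n(\eps_{i+1})$ elements of $P_i$, as many elements of $Q_i$, and one further element of $P_i\setminus\acl(C_i)$.

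Fix $t$. For $i\leq t$, a \emph{code over $C_i$ of weight $\delta$} consists of a finite tuple $y$ from $U\cup V$, a subtuple $\Lambda$ of $y$, and $w\in W^2\cap\dcl(y)$, such that
\[\mu(y/C_i)\leq\delta\qquad\text{and}\qquad C_t\subseteq\dcl(C_iw\Lambda).\]
Its \emph{length} is $|\Lambda|$. We show by downward induction on $i$ that there is a code over $C_i$ of weight $\sqrt{\eps_i}$ and length at most $2$. For $i=t$, take $y$ empty and $w=0$.

Given such a code over $C_{i+1}$, append $e_i$ to both $y$ and $\Lambda$. Put $L=\log(1/\eps_i)$. By Lemma \ref{fibre}, this gives a code over $C_i$ of weight $(|e_i|+\kappa)\eps_i\leq L^4\eps_i$ and of length at most $L^4$. We now shorten it in rounds.

Suppose we have a code over $C_i$ of weight $\delta$ and length $r$, where $\eps_i\leq\delta\leq\sqrt{\eps_i}/2$ and $3\leq r\leq L^4$. Padding with zeros, divide $\Lambda$ into at most $r/2+1$ pairs, each from $U$ or from $V$. By Lemma \ref{scales}, choose $C_i$-definable subsets of $U$ and of $V$ with sizes in $(2\delta,2L^4\delta]$. Absorb the pairs into $w$ one at a time by Lemma \ref{hash}, taking the multipliers from these two sets. At each application, let $Z$ be defined by the type of the current $w$ and the remaining entries of $\Lambda$, over $C_i$ and the multipliers already chosen in this round. Over those parameters, this tuple is definable from $y$. So $\mu(Z)\leq\delta$, and the lemma applies.

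Let $\Lambda'$ be the tuple of multipliers and let $w'$ be the final value of $w$. Undoing the steps in reverse order shows that $w\Lambda\subseteq\dcl(C_iw'\Lambda')$. Hence $(y\Lambda',\Lambda',w')$ is a code over $C_i$ of weight $\delta+2L^8\delta\leq L^9\delta$ and of length at most $r/2+1$.

After $O(\log L)$ rounds the length is at most $2$. Throughout, the weight is at most $L^{O(\log L)}\eps_i$, which is less than $\sqrt{\eps_i}/2$. This completes the induction.

For $i=0$, we find that $C_t$ is definable over $C_0$, two elements of $W$, and two elements of $U\cup V$. But $C_t$ contains at least $t$ distinct elements of $U$, and $t$ is arbitrary. This contradicts Fact \ref{RN}(2).
\end{proof}

\section{Limits of subspaces in NSOP$_3$ theories}\label{sec:limits}

In this section $T$ is NSOP$_3$, and all subspaces lie in $\emptyset$-definable spaces. An \emph{indiscernible sequence of subspaces} is a sequence $H_i=H(a_i)$, where $H(y)$ is a definable family and $(a_i)$ is indiscernible. The index set is $\Q$ unless stated otherwise. We write $H_I=\bigcap_{i\in I}H_i$.

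\subsection{A chain condition}

We begin by restating, in terms of subspaces, the pattern that gives SOP$_3$ in \cite{DMRS}.

\begin{lemma}\label{grid}
For any definable family of subspaces there is a bound on the $n$ for which one can find members $H_1,\dots,H_n,K_1,\dots,K_n$ and vectors $e_{ij}$, for $i,j\leq n$, such that
\[e_{ij}\in H_{i'}\ \ (i'\neq i),\qquad e_{ij}\in K_{j'}\ \ (j'\neq j),\qquad e_{ij}\notin H_i+K_j.\]
\end{lemma}

\begin{proof}
Let $c_i=\sum_{j\geq i}e_{ij}$. The vector $\sum_{i>k}c_i$ lies in $K_j$ for $j\leq k$ and in $c_i+H_i$ for $i>k$. For $i<j$ we have $c_i\equiv e_{ij}$ modulo $K_j$, so $c_i+H_i$ and $K_j$ are disjoint. Apply Fact \ref{SOP3} to the formulas $x\in K_i$ and $x\in c_i+H_i$.
\end{proof}

\begin{lemma}\label{position}
Let $H_i=H(a_i)$ be an indiscernible sequence of subspaces. Let $B\subseteq\Q$ be finite and let $L$ be a subspace definable over $(a_i)_{i\in B}$. If $H_J\subseteq L$ for some finite $J$ disjoint from $B$, then $H_J\subseteq L$ for every $J$ of large enough cardinality.
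\end{lemma}

\begin{proof}
Let $\beta\in B$ and write $J=J_0\cup J_1$, where $J_1$ is the part of $J$ in the interval of $\Q\setminus B$ immediately to the left of $\beta$. We claim that $J_1$ can be replaced by a finite set immediately to the right of $\beta$.

Work in an open interval around $\beta$ containing no other point of $B\cup J_0$. Let $L(\beta')$ be the subspace obtained from $L$ by moving $\beta$ to $\beta'$. By indiscernibility, $H_{J_0\cup J'}\subseteq L(\beta')$ whenever $J'<\beta'$ and $|J'|=|J_1|$. If the claim fails, then $H_{J_0\cup J'}\not\subseteq L(\beta')$ for all finite $J'>\beta'$. Given $2n$ indices $\beta'<J'$, choose a witness to each of these non-inclusions. A random vector in the span of the witnesses avoids each $L(\beta')$ with probability at least $1/2$, so some vector avoids $n$ of them. By indiscernibility, for \emph{any} $n$ indices $\beta'<J'$, some vector in $H_{J_0\cup J'}$ avoids all the corresponding $L(\beta')$.

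Now take $J'_1<\beta_1<J'_2<\beta_2<\cdots$ with $|J'_i|=|J_1|$. The formulas $x\notin L(\beta_i)$ and $x\in H_{J_0\cup J'_i}$ satisfy the conditions of Fact \ref{SOP3}. This contradiction proves the claim.

The same argument works from right to left. So every interval of $\Q\setminus B$ contains a finite $J$ with $H_J\subseteq L$. The lemma follows from indiscernibility and the pigeonhole principle.
\end{proof}

\begin{theorem}\label{chain}
Let $(H_i)$ be an indiscernible sequence of subspaces. Then $H_I+H_J$ is the same subspace for all infinite sets $I<J$.
\end{theorem}

\begin{proof}
By compactness, $H_I+H_J$ is the intersection of the $H_A+H_B$, for finite $A\subseteq I$ and $B\subseteq J$. So it suffices to show that $H_{I'}\subseteq H_A+H_B$ for all finite $A<B$ and all infinite $I'$. If this fails, then by Lemma \ref{position} we have $H_{J'}\not\subseteq H_A+H_B$ for every finite $J'$ disjoint from $A\cup B$. By indiscernibility, this holds for all $A<B$ of the same cardinalities. Choose such sets $A_1<\dots<A_n<B_1<\dots<B_n$. Then the subspaces $H_{A_i}$ and $H_{B_j}$ contradict Lemma \ref{grid}.
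\end{proof}

We call this subspace the \emph{limit} of the sequence, and denote it by $H^*$. It is an intersection of definable subspaces, and it contains $H_I$ for every infinite $I$.

\begin{corollary}\label{limits}
\begin{enumerate}
\item For infinite $I_0<\dots<I_r$, the map $H^*\to\prod_sH^*/H_{I_s}$ is surjective. In particular, given $x_1,\dots,x_n\in H^*$, there is $x\in H^*$ with $x-x_i\in H_i$ for all $i\leq n$.
\item Let $f$ be a $\emptyset$-definable $r$-linear map and let $(H^1_i,\dots,H^r_i)_{i\in\Q}$ be indiscernible. If $f$ vanishes on each $H^1_i\times\dots\times H^r_i$, then it vanishes on the product of the limits.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) follows by induction from $H_{I_0\cup\dots\cup I_{s-1}}+H_{I_s}=H^*$.

(2) By (1), each element of the $j$-th limit is a sum of vectors which lie in $H^j_{I_s}$ for all but at most one $s\in\{0,\dots,r\}$. Choose one such vector for each $j$. Some $s$ is exceptional for none of the $r$ vectors, so $f$ vanishes on them.
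\end{proof}

\subsection{Limits without parameters}

The separation step in the next proof is related to the metric form of Neumann's lemma due to Conant and Hanson \cite{CH}. It uses a standard observation on finite partitions of groups, for which see \cite{PB}.

\begin{proposition}\label{free}
For every definable subspace $H(a)$, there is an indiscernible sequence of conjugates of $H(a)$ whose limit is $\acl(\emptyset)$-definable.
\end{proposition}

\begin{proof}
Let $\II$ be the type-definable set of indiscernible $\omega$-sequences of conjugates of $a$. For $I\in\II$, put
\[L_j(I)=\bigcap_{1\leq k\leq j}\bigl(H_{[0,k)}+H_{[k,2k)}\bigr),\]
where the intervals are taken in $\omega$. By Lemma \ref{position} and Theorem \ref{chain}, $\bigcap_jL_j(I)$ is the limit of any extension of $I$ to an indiscernible sequence indexed by $\Q$. We call it the limit of $I$.

Say that $I$ and $I'$ are \emph{parallel} if the concatenations $II''$ and $I'I''$ are indiscernible for some $I''\in\II$. This condition is type-definable, and parallel sequences have the same limit. By compactness, for each $j$ there is $s(j)$ such that $L_{s(j)}(I)\subseteq L_j(I')$ for all parallel $I,I'$. Let $R_m(I,I')$ say that
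\[L_{s(j)}(I)\subseteq L_j(I')\quad\text{and}\quad L_{s(j)}(I')\subseteq L_j(I)\qquad\text{for all }j\leq m.\]
This defines an invariant graph on $\II$. It depends only on the first $r_m$ terms of each sequence, for some $r_m$. Let $\mathcal B_m$ be the set of $I\in\II$ whose orbit under $\Gamma=\Aut(\M)$ is covered by finitely many balls of radius $2$ in this graph. The sets $\mathcal B_m$ decrease, and membership in $\mathcal B_m$ depends only on the type of the first $r_m$ terms.

Suppose first that all $\mathcal B_m$ are nonempty. By compactness, some $I$ lies in all of them. Two sequences whose $R_m$-distance is at most $4$ for every $m$ have the same limit. So the limit $K$ of $I$ has at most $2^{\aleph_0}$ conjugates. The relation ``$x$ and $x'$ lie in the same conjugates of $K$'' is then an invariant equivalence relation with boundedly many classes. It is therefore $\emptyset$-definable and finite. Hence $K$ is $\acl(\emptyset)$-definable, as required.

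It remains to rule out $\mathcal B_m=\emptyset$. Assume this, and write $R=R_m$ and $r=r_m$.

\textbf{Claim}: For every finite $\mathcal F\subseteq\II$ there is $\sigma\in\Gamma$ such that $R(I,\sigma I')$ fails for all $I,I'\in\mathcal F$.

\emph{Proof of Claim}: Otherwise $\Gamma$ is covered by the sets $\{\sigma:R(I,\sigma I')\}$. Choose as few of them as possible, $S_1,\dots,S_k$, such that $\Gamma=D(S_1\cup\dots\cup S_k)$ for some finite $D\subseteq\Gamma$. If $g\notin DS_1S_1^{-1}$, then $gS_1$ is disjoint from $DS_1$. So $S_1\subseteq g^{-1}D(S_2\cup\dots\cup S_k)$, contradicting minimality. Thus $\Gamma=DS_1S_1^{-1}$. Write $S_1=\{\sigma:R(I,\sigma I')\}$. For $\sigma,\tau\in S_1$, both $I$ and $\sigma\tau^{-1}I$ are adjacent to $\sigma I'$. So the balls of radius $2$ around the $dI$, for $d\in D$, cover the orbit of $I$. Then $I\in\mathcal B_m$, a contradiction. This proves the claim.

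Call two finite sets of conjugates of $a$ \emph{separated} if there are no adjacent $I,I'\in\II$ whose first $r$ terms lie in the first and the second set respectively. By the claim, any finite set has a conjugate which is separated from any given finite set.

Fix $n\geq r$. By Ramsey's theorem, choose $h$ so that every sequence of $h$ conjugates of $a$ has a subsequence of length $2n$ which is indiscernible for tuples of length at most $n$. Build trees labelled by conjugates of $a$ as follows. The tree $\Theta_1$ is a single node. The tree $\Theta_{k+1}$ is a root joined to $2^h+1$ conjugates of $\Theta_k$ whose sets of labels are pairwise separated.

Read each branch of $\Theta_h$ from the leaf to the root, and colour it with the set of positions of such a subsequence. There are at most $2^h$ colours. Applying the pigeonhole principle from the leaves upwards, we find a full binary subtree of height $h$ all of whose branches have the same colour. It has two branches on which the last $n$ selected nodes coincide, while the first $n$ lie in separated subtrees. Letting $n\to\infty$, compactness gives parallel $I,I'\in\II$ for which $R(I,I')$ fails. This contradicts the choice of the numbers $s(j)$.
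\end{proof}

\section{Neostability and the nilpotency class}\label{sec:class}

We now assume that $T$ is NSOP$_1$, and fix a countable model $N\prec\M$. A \emph{Morley sequence} of a subspace $H(a)$ is a sequence $(H(a_i))_{i\in\Q}$, where $(a_i)$ is a Morley sequence over $N$ in a global $N$-invariant extension of $\tp(a/N)$. Two subspaces \emph{meet} if their intersection is infinite. The ambient spaces and maps in this section are $\acl(\emptyset)$-definable. Naming finitely many algebraic elements, we may treat them as $\emptyset$-definable.

\subsection{Germs and thick subspaces}

\begin{definition}
A \emph{germ} in a space $X$ is an infinite subspace $P$ which is an intersection of $N$-definable subspaces and has the following properties:
\begin{enumerate}
\item[(G1)] every $N$-definable subspace which meets $P$ contains $P$;
\item[(G2)] if a definable subspace $H$ meets $P$, then so does $H_\Q$, for every Morley sequence $(H_i)$ of $H$.
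\end{enumerate}
\end{definition}

\begin{lemma}\label{germs}
Every infinite $N$-definable subspace $P_0\leq X$ contains a germ.
\end{lemma}

\begin{proof}
Enumerate the formulas $\eta_n(x;y)$ over $N$. If some instance of $\eta_n$ over $N$ defines a subspace meeting $P_n$, let $P_{n+1}$ be the intersection of one such subspace with $P_n$. Otherwise let $P_{n+1}=P_n$. Then $P=\bigcap P_n$ is infinite and satisfies (G1).

Suppose $H(a)$ meets $P$, and let $\theta(y)\in\tp(a/N)$. Consider the step for the formula $\theta(y)\wedge x\in H(y)$. Since $N\prec\M$ and $\exists^\infty$ is eliminated, a suitable instance existed at that step. So some $a'\in\theta(N)$ satisfies $P\subseteq H(a')$. Hence $\tp(a/N)$ has a global extension $q$ which is finitely satisfiable in $\{a'\in N:P\subseteq H(a')\}$. This type is $N$-invariant and implies $b\in H(y)$ for every $b\in P$. Thus each formula ``$x_1,\dots,x_k$ are distinct elements of $P_n\cap H(y)$'' is consistent along a Morley sequence in $q$. Fact \ref{Kim} and compactness give (G2).
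\end{proof}

\begin{lemma}\label{uniform}
Let $H$ and $K$ be definable subspaces and let $P$ be a germ.
\begin{enumerate}
\item The limit $H^*$ of a Morley sequence of $H$ is an intersection of $N$-definable subspaces. If $H$ meets $P$, then $P\subseteq H^*$.
\item If $H$ and $K$ meet $P$, then so does $H\cap K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Two Morley sequences in the same invariant type have a common continuation, and so the same limit. Hence $H^*$ is $N$-invariant, and so type-definable over $N$. By compactness, any definable subspace containing $H^*$ contains an $N$-definable superset of $H^*$. It then contains the $N$-definable subspace which that set generates. This proves the first statement. The second follows from (G2) and (G1).

(2) Suppose not. Intersecting $H$ with an $N$-definable subspace containing $P$, we may assume that $H\cap K$ is finite. Let $(H_i,K_i)$ be a Morley sequence of the pair, and let $x_1,x_2,x_3\in P$. For every $N$-definable subspace $X'\supseteq P$, the limit of $(X'\cap H_i)$ lies between $P$ and $X'$. By Corollary \ref{limits}(1) and compactness, there is $y\in P$ with $y-x_i\in H_i$ for $i=1,2,3$. Likewise there is $z\in P$ with $z-x_i\in K_i$ for $i=1,2,3$. As $H_i\cap K_i$ is finite, the three $x_i$ are algebraic over $y$, $z$, and the parameters of these six subspaces. This contradicts Lemma \ref{pairing} for $P$.
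\end{proof}

\begin{definition}
A definable subspace of $X$ is \emph{thick} if it meets every germ in $X$. We write $X_\infty$ for the intersection of the $N$-definable thick subspaces of $X$.
\end{definition}

Thick subspaces are closed under finite intersections, by Lemma \ref{uniform}(2), and $X_\infty$ contains every germ. The next two results say that annihilators are often thick, and that passing to thick subspaces does not kill a multilinear map.

\begin{proposition}\label{annihilators}
Let $X\times Y\to W$ be bilinear, with $X$ and $Y$ infinite. Then $\Ann(y)$ is thick for every $y\in Y_\infty$, and symmetrically.
\end{proposition}

\begin{proof}
For a germ $P\leq X$, let $Y_P=\{y\in Y:\Ann(y)\text{ meets }P\}$. This is a subspace, by Lemma \ref{uniform}(2). For $x\in P\setminus N$, let $H^*_x$ be the limit of a Morley sequence $(\Ann(x_i))$ of $\Ann(x)$. The $x_i$ are distinct elements of $P$, so the intersection of any infinitely many $\Ann(x_i)$ lies in $Y_P$. Hence $H_x^*\subseteq Y_P$.

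Let $Q\leq Y$ be a germ. By Theorem \ref{vanishing} and compactness, there is $x\in P\setminus N$ whose annihilator meets $Q$. By Lemma \ref{uniform}(1), $Q\subseteq H_x^*\subseteq Y_P$. Exchanging the roles of $P$ and $Q$, we see that the annihilator of \emph{every} element of $P$ meets $Q$.

As $Q$ was arbitrary, $\Ann(x)$ is thick for each $x\in P\setminus N$. By Lemma \ref{uniform}(1), $H_x^*$ is then an intersection of $N$-definable thick subspaces. So $Y_\infty\subseteq H_x^*\subseteq Y_P$ for every germ $P$.
\end{proof}

\begin{proposition}\label{nondegenerate}
Let $X_1,\dots,X_r$ be minimal spaces.
\begin{enumerate}
\item If the $K_j\leq X_j$ are thick and $N$-definable, then some indiscernible sequence of conjugates of $(K_1,\dots,K_r)$ has limits $X_1,\dots,X_r$.
\item A $\emptyset$-definable multilinear map on $\prod X_j$ which vanishes on a product of thick subspaces is zero.
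\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma \ref{germs}, $K_j$ meets every infinite $N$-definable subspace of $X_j$. Since $N\prec\M$, it meets every infinite definable subspace. The same holds for its conjugates, so any small family of them has infinite intersection. Apply Proposition \ref{free} to $\prod K_j$. The limit in each factor is infinite and $\acl(\emptyset)$-definable, so it is all of $X_j$.

(2) Take a Morley sequence of the tuple of thick subspaces. By Corollary \ref{limits}(2), the map vanishes on the product of the limits. By Lemma \ref{uniform}(1) and compactness, it vanishes on a product of $N$-definable thick subspaces. Now apply (1) and Corollary \ref{limits}(2) again.
\end{proof}

\begin{corollary}\label{commuting}
Let $X_1,\dots,X_r$ be infinite spaces, with a bilinear product given for each pair of distinct indices. Let $D\subseteq\prod X_j$ be a definable set which intersects every product of thick subspaces. Then there is an infinite sequence in $D$ such that all products of coordinates taken from two different terms are zero.
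\end{corollary}

\begin{proof}
Choose the terms one at a time in $D\cap\prod(X_j)_\infty$. By Proposition \ref{annihilators}, the coordinates of the earlier terms have thick annihilators. By compactness, the next term can be chosen inside all of them.
\end{proof}

\subsection{The Jacobi identity}

\begin{theorem}\label{Jacobi}
Let $X,Y,Z$ be connected abelian groups. Suppose we are given $\acl(\emptyset)$-definable biadditive maps of abelian groups, written as products, such that
\[(xy)z+(yz)x+(zx)y=0\qquad\text{for all }x\in X,\ y\in Y,\ z\in Z.\]
Then each of the three terms is identically zero.
\end{theorem}

\begin{proof}
Let $f(x,y,z)=((xy)z,(yz)x,(zx)y)$ and suppose $f\neq0$. We first reduce to minimal spaces. The group $W$ generated by the values of the three terms has finite exponent. Choose a prime $p$ with $W\neq pW$, and work modulo $pW$. Shrink $X$, $Y$ and $Z$ until $f$ vanishes whenever one of them is replaced by a proper connected subgroup. Then factor out of $X$ the elements $x$ with $f(x,Y,Z)=0$, and factor out of $XY$ the elements $w$ with $wZ=0$. Do likewise in the other two variables. All maps remain well defined, and all groups become spaces over $\F_p$.

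The new $X$ is nonzero and connected, hence infinite. Each proper $\acl(\emptyset)$-definable subspace of it is finite, since the connected component of its preimage has been factored out. So $X$, $Y$ and $Z$ are minimal. By the identity,
\begin{equation}
f(x,y,z)=0\quad\text{whenever two of }xy,\ yz,\ zx\text{ are zero.}\tag{$\dagger$}
\end{equation}

Since thick subspaces are closed under intersection, one of the following holds after a cyclic permutation of the variables.

\textbf{Case 1}: Every product of thick subspaces contains a triple with $f(x,y,z)\neq0$ and $zx=0$. Let $D$ be the set of these triples, and put $Y^\circ=Y$.

\textbf{Case 2}: There are thick $X^\circ,Y^\circ,Z^\circ$ on whose product $f(x,y,z)=0$ whenever \emph{one} of $xy$, $yz$, $zx$ is zero. Let $D$ be the set of triples in this product with $f(x,y,z)\neq0$. By Proposition \ref{nondegenerate}(2), $D$ intersects every product of thick subspaces.

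In both cases, Corollary \ref{commuting} gives triples $(x_{ij},y_{ij},z_{ij})\in D$, for $i,j\leq n$, such that all products between different triples vanish. Put
\[a_i=\sum_jx_{ij},\qquad b_j=\sum_iz_{ij},\]
\[H_i=\{y\in Y^\circ:a_iy=0\},\qquad K_j=\{y\in Y^\circ:yb_j=0\}.\]
Then $y_{ij}\in H_{i'}$ for $i'\neq i$, and $y_{ij}\in K_{j'}$ for $j'\neq j$. By $(\dagger)$, all mixed terms in the expansion of $f(a_i,y_{ij},b_j)$ vanish. So
\[f(a_i,y_{ij},b_j)=f(x_{ij},y_{ij},z_{ij})\neq0.\]

On the other hand, $f(a_i,\cdot,b_j)$ vanishes on $H_i$ and on $K_j$. In Case 1 this follows from $(\dagger)$, because $b_ja_i=z_{ij}x_{ij}=0$. In Case 2 it follows from the choice of $X^\circ,Y^\circ,Z^\circ$. Hence $y_{ij}\notin H_i+K_j$. As $n$ is arbitrary, this contradicts Lemma \ref{grid}.
\end{proof}

\subsection{Groups and rings}

\begin{proof}[Proof of the Main Theorem]
Name the parameters of $G$. By Fact \ref{Macpherson}, $G$ has a largest nilpotent normal subgroup, which has finite index. This subgroup is invariant, hence $\emptyset$-definable. So $G^0$ is nilpotent. The terms $\gamma_i$ of its lower central series are $\emptyset$-definable, and $\gamma_1/\gamma_2$ is connected. The commutator makes $\bigoplus_i\gamma_i/\gamma_{i+1}$ a Lie ring, and the triple brackets of elements of $\gamma_1/\gamma_2$ generate $\gamma_3/\gamma_4$. Theorem \ref{Jacobi}, with $X=Y=Z=\gamma_1/\gamma_2$, gives $\gamma_3=\gamma_4$. As $G^0$ is nilpotent, $\gamma_3=1$.
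\end{proof}

\begin{corollary}
Let $R$ be a Lie ring or an associative ring interpretable in an $\omega$-categorical NSOP$_3$ theory. Then $R$ has a definable subring of finite index, not necessarily unital, in which every product of three elements is zero.
\end{corollary}

\begin{proof}
Name the parameters of $R$, and let $X=Y=Z$ be the connected component $R^0$ of the additive group. Apply Theorem \ref{Jacobi} to the Jacobi identity, or to the identity $(xy)z-x(yz)+0=0$. The subring $R^0+R^0R^0$ is as required.
\end{proof}

\begin{corollary}\label{stable}
Let $G$ be a $\emptyset$-definable group. If $T$ is simple, then $[G^0,G^0]$ is finite. If $T$ is stable, then $G^0$ is abelian.
\end{corollary}

\begin{proof}
As $G^0$ has class at most $2$, it suffices to consider a biadditive map on connected abelian groups $X$ and $Y$. We show that $XY=0$ in the stable case and that $XY$ is finite in the simple case.

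Suppose $XY\neq0$. As in Theorem \ref{Jacobi}, we may assume that $X$ and $Y$ are minimal spaces. Proposition \ref{nondegenerate}(2) and Corollary \ref{commuting} give $x_i,y_i$ such that $x_iy_j\neq0$ exactly when $i=j$. The sums $\sum_{j\in J}y_j$ then witness the independence property, so $T$ is unstable.

Now suppose that $T$ is simple and $XY$ is infinite. Reduce modulo a prime so that $XY$ stays infinite. Shrink $X$ and $Y$ until the products $X'Y$ and $XY'$ are finite for all proper connected subgroups $X'$ and $Y'$. Factor out the finite group generated by these products, and then the annihilators of $X$ and of $Y$. Again $X$ and $Y$ become minimal spaces.

For any indiscernible sequence of subspaces, $H^*\cap H_i$ has finite index in $H^*$. Otherwise the cosets of the $H_i$ would witness TP$_2$, by Corollary \ref{limits}(1). By Lemma \ref{uniform}(1) and compactness, a thick subspace of $Y$ therefore contains a subspace of finite index in some $N$-definable thick $K$. By Proposition \ref{nondegenerate}(1) and the same observation, $K$ has finite index in $Y$.

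So $xY$ is finite for every $x$ in the infinite space $X_\infty$, and hence for every $x\in X$ by minimality. Symmetrically, each $Xy$ is finite. These cardinalities are bounded, by Fact \ref{RN}. Thus the Heisenberg group of the bilinear map has conjugacy classes of bounded size. By B.~H.~Neumann's theorem \cite{Neu}, its derived subgroup $XY$ is finite. This is a contradiction.
\end{proof}

\begin{remark}
The Main Theorem is optimal in both its hypothesis and its conclusion. The group $\mathbf G_{c,p}$ contains the restricted direct power $F^{(\omega)}$ of any finite group $F$ of class $c$ and exponent $p$. A homomorphism from $F^{(\omega)}$ to a finite group agrees on infinitely many factors, and so kills the diagonal of any $p$ of those factors. Hence every subgroup of finite index in $\mathbf G_{c,p}$ contains a copy of $F^{(\omega)}$. By \cite{DMRS}, it follows that NSOP$_4$ imposes no bound on the class, and that an $\omega$-categorical NSOP$_1$ group need not be finite-by-abelian-by-finite.
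\end{remark}

The group $\mathbf G_{c,p}$ also has the $(c-1)$-independence property \cite{DMRS}. Our methods do not decide whether this too is forced by the nilpotency class. For $k=1$, see Krupi\'nski \cite{Kru}.

\begin{question}
Does every $\omega$-categorical $k$-dependent group have a subgroup of finite index which is nilpotent of class at most $k$?
\end{question}

\end{document}
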